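\documentclass[12pt,final]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb,enumerate}
\usepackage{fullpage}
\usepackage[colorlinks,citecolor=blue,urlcolor=blue]{hyperref}
\newtheorem{lemma}{Lemma}
\newtheorem{assume}{Assumption}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newcommand{\dZ}{\mathbb Z}
\newcommand{\dR}{\mathbb R}
\newcommand{\dT}{\mathbb T}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cX}{\mathcal X}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cG}{\mathcal G}
\newcommand{\cF}{\mathcal F}
\newcommand{\cD}{\mathcal D}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cW}{\mathcal W}
\newcommand{\rate}{\mathfrak c}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\dtv}{{\rm d}_{\textsc{tv}}}
\newcommand{\tmix}{{\rm t}_{\textsc{mix}}}
\DeclareMathOperator{\Ent}{Ent}
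\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\dv}{div}

\title{Entropy and conservation: cutoff for Kawasaki dynamics\\ up to the critical temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We study reversible conservative lattice gases on the torus $(\dZ/N\dZ)^d$ under a strong spatial mixing condition. The dimension, the finite-range interaction and the positive local jump rates are otherwise arbitrary, and no monotonicity, curvature or gradient condition is needed. We determine the exact exponential rate at which the worst-case relative entropy decays, and prove cutoff, in total variation and in entropy, at time $\frac{d}{2\lambda}N^2\log N$. Here $\lambda$ is the spectral gap of the heat equation with the Green-Kubo diffusion matrix. In particular, the Kawasaki dynamics of the Ising model has a cutoff in every dimension, at every density, and at every temperature above the critical one. The proof rests on a feedback between two estimates: finitely many Fourier modes control the entropy, and an entropy bound forces those modes to relax linearly.
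\end{abstract}

\section{Introduction}

\paragraph{Conservative lattice gases.} Fix integers $d,r\ge1$. Distances are measured in the sup norm, and $\tau_x$ denotes translation by $x$. The energy of a configuration $\eta$ with values in $\{0,1\}$ is
\[
\cH(\eta):=\sum_A\Phi_A\prod_{x\in A}\eta_x,
\]
where the real numbers $\Phi_A$ are translation invariant and vanish when the diameter of $A$ exceeds $r$. For a nearest-neighbor bond $b$, let $\eta^b$ be obtained by exchanging the values at the two ends of $b$, and set $\nabla_bf(\eta):=f(\eta^b)-f(\eta)$. We are given translation-covariant rates $\rate_b(\eta)>0$, which depend only on the sites within distance $r$ of $b$ and satisfy detailed balance: $\rate_b(\eta)=\rate_b(\eta^b)e^{-\nabla_b\cH(\eta)}$. The \emph{Kawasaki dynamics} on $\dT_N:=(\dZ/N\dZ)^d$ is the Markov process $(X_t)_{t\ge0}$ with generator and semi-group
\[
Lf:=\sum_b\rate_b\nabla_bf,\qquad P_t:=e^{tL}.
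\]
It is irreducible on the set $\cX_N$ of configurations with $n$ particles, and reversible with respect to the law $\pi_N\propto e^{-\cH}$ on $\cX_N$. Throughout, $N\to\infty$ and $n/N^d\to\rho\in(0,1)$.

\paragraph{Bulk diffusivity.} Given a finite region $\Lambda$ of $\dZ^d$ or of a torus, a boundary condition $\xi$ and a field $h\in\dR^\Lambda$, let $\mu_\Lambda^{\xi,h}\propto\exp(-\cH+\sum_xh_x\eta_x)$ be the associated Gibbs measure.

\begin{assume}[Strong spatial mixing]\label{as:ssm}
There are $C,c>0$ such that, for all $\Lambda$, $h$ and $U\subseteq\Lambda$, and all $\xi,\xi'$ differing at a single site $z\notin\Lambda$, the marginals of $\mu_\Lambda^{\xi,h}$ and $\mu_\Lambda^{\xi',h}$ on $U$ are within total-variation distance $Ce^{-c\,{\rm dist}(z,U)}$.
\end{assume}

This condition does not involve the rates. We verify it in Section \ref{sec:app} for the Ising model at every $\beta<\beta_c$, for all weak interactions, and for all interactions in dimension one. It implies that each constant field has a unique Gibbs measure on $\dZ^d$, and that exactly one of these has density $\rho$. We write $\langle\cdot\rangle$ for expectation under that measure, and $\chi:=\sum_x\Cov(\eta_0,\eta_x)\in(0,\infty)$ for its compressibility. With $b_i:=\{0,e_i\}$, the \emph{Green-Kubo diffusion matrix} \cite{Spohn} is the symmetric matrix $D=D(\rho)$ defined by
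\begin{equation}\label{eq:GK}
p\cdot Dp:=\frac1{2\chi}\inf_F\sum_{i=1}^d\Big\langle\rate_{b_i}\Big(p_i(\eta_0-\eta_{e_i})+\nabla_{b_i}\sum_x\tau_xF\Big)^2\Big\rangle,
\end{equation}
where $F$ ranges over \emph{local} functions, meaning functions of finitely many sites. It is positive definite, as we shall check along the way. Set
\[
\lambda_k:=4\pi^2\,k\cdot Dk\quad(k\in\dZ^d),\qquad\lambda:=\min_{k\ne0}\lambda_k.
\]

\paragraph{Main result.} Writing $H(\cdot\,|\,\cdot)$ for relative entropy, we consider
\[
H_N(t):=\max_{\eta\in\cX_N}H\big(P_t(\eta,\cdot)\,|\,\pi_N\big),\qquad d_N(t):=\max_{\eta\in\cX_N}\dtv\big(P_t(\eta,\cdot),\pi_N\big),
\]
and the mixing time $\tmix(\varepsilon):=\inf\{t\colon d_N(t)\le\varepsilon\}$.

\begin{theorem}[Main result]\label{th:main}
Suppose that Assumption \ref{as:ssm} holds. Fix $s>0$ and let $t=\frac s\lambda N^2\log N$.
\begin{enumerate}[(i)]
\item If $s<d/2$, then $H_N(t)=N^{d-2s+o(1)}$ and $d_N(t)\to1$.
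\item If $s>d/2$, then $H_N(t)\to0$ and $d_N(t)\to0$.
\end{enumerate}
In particular, there is a cutoff: for every $\varepsilon\in(0,1)$,
\[
\tmix(\varepsilon)=(1+o(1))\,\frac d{2\lambda}\,N^2\log N.
\]
\end{theorem}

\paragraph{Relation to previous works.} Caputo, M\"unch and Salez \cite{CMS} showed that, under non-negative sectional curvature, $P_t$ contracts entropy at least as much as it contracts the Wasserstein distance. For exclusion, interchange and zero-range dynamics on a segment, this gives entropy decay on the correct diffusive scale. Two obstacles separate such an estimate from Theorem \ref{th:main}. The required couplings are not available for general interacting gases. Moreover, a Wasserstein contraction rate never exceeds the spectral gap, so it misses the rate in Theorem \ref{th:main} by a factor of two already for simple exclusion.

For interacting gases, Lu and Yau \cite{LY} proved that the spectral gap in a cube of side $N$ is of order $N^{-2}$. Yau \cite{Yau} and Cancrini, Martinelli and Roberto \cite{CMR} did the same for the log-Sobolev constant. These results bound the mixing time up to an unspecified factor.

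Cutoff is known for simple exclusion, by work of Lacoin in dimension one \cite{Lac1,Lac2}, following Wilson \cite{Wilson}; see Hermon, Kozma and Salez \cite{HKS} for a recent universality result. It is also known for one-dimensional convex interfaces \cite{CLL} and for mean-field zero-range processes \cite{HS}. Those models have explicit eigenfunctions or a mean-field structure. For the non-conservative Glauber dynamics, cutoff was established by Lubetzky and Sly \cite{LS}; see also \cite{YS}. The general criterion of Pedrotti and Salez \cite{PS} requires a Poincar\'e inequality for the law at time $t$, which we do not know how to verify here.

To our knowledge, cutoff was not previously known for the Kawasaki dynamics of the lattice Ising model at any fixed $\beta>0$, nor for exclusion with non-gradient rates of the above type.

\paragraph{Strategy.} A hydrodynamic limit describes times of order $N^2$, with errors that are small on the macroscopic scale. Cutoff requires following the system $\log N$ times longer, until the signal has shrunk to the size of the equilibrium fluctuations. We do this by alternating two estimates. Fourier modes are normalized to be of order one at equilibrium.
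\begin{enumerate}
\item If the density of the law is at most $e^{O(y^2)}$, then each low mode follows the linear heat equation for a time $O(N^2)$, with an error $o(y)$ (Proposition \ref{pr:linear}).
\item If the low modes remain of size $O(z)$ for a time $N^2$, where $z/y$ is a small constant, then the density drops to $e^{O(z^2)}$ (Proposition \ref{pr:lsi} and Lemma \ref{lm:gross}).
\end{enumerate}
The second estimate restores the hypothesis of the first at a smaller scale. A round of duration $TN^2$ loses only a factor independent of $T$, so the sharp rate emerges as $T\to\infty$.

Several ingredients are borrowed. The decomposition of the current in Section \ref{sec:current} is Varadhan's non-gradient method \cite{Var}, developed for Gibbs measures by Varadhan and Yau \cite{VY}. We prove the version we need, averaging over nested cubes as in \cite{GGM}. Splitting the entropy into block densities and a fast remainder is the two-scale idea of \cite{LY,GOVW}. Moderate deviations from hydrodynamics were studied for simple exclusion in \cite{GQ}.

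\paragraph{What remains open.} We do not identify the cutoff window or the limit profile. We expect a window of order $N^2$, but the proof only gives $o(N^2\log N)$.

\section{Proof of the main result}

Constants $C,c>0$ depend only on the model and on $\rho$, unless a subscript indicates otherwise. Statements about $\dT_N$ are meant for large $N$. A quantity is \emph{negligible} if it is $O(N^{-j})$ for every $j$, uniformly in the initial measure and in the scale $y$ under consideration. \emph{Finite energy} refers to the fact that, for bounded fields, modifying $j$ sites changes a Gibbs weight by a factor at most $C^j$. We write $\Lambda_m:=\{-m,\ldots,m\}^d$ and $\cN_\Lambda:=\sum_{x\in\Lambda}\eta_x$.

Let $\mu$ be the Gibbs measure on $\{0,1\}^{\dT_N}$ whose constant field is chosen so that the mean number of particles is $n$. This field stays bounded, and Assumption \ref{as:ssm} gives $\mu(g)\to\langle g\rangle$ for local $g$. Note that $\pi_N=\mu(\cdot\,|\,\cX_N)$, and that $L$ is self-adjoint in $L^2(\mu)$ with Dirichlet form
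\[
\cE(f):=\frac12\sum_b\mu\big(\rate_b(\nabla_bf)^2\big).
\]

The proof uses one deep published result, the log-Sobolev inequality of \cite{Yau,CMR}. Under Assumption \ref{as:ssm}, if $\nu$ is the Gibbs measure in a cube $\Lambda\subset\dZ^d$ of side $\ell$, with any boundary condition and conditioned on any value of $\cN_\Lambda$, then
\begin{equation}\label{eq:yau}
\Ent_\nu(f^2)\le C\ell^2\sum_{b\subset\Lambda}\nu\big((\nabla_bf)^2\big),\qquad\text{and hence}\qquad\Var_\nu(f)\le C\ell^2\sum_{b\subset\Lambda}\nu\big((\nabla_bf)^2\big).
\end{equation}

\subsection{Equilibrium estimates}

Let ${\rm osc}_x(g)$ be the largest change in $g$ caused by flipping the site $x$. The first lemma is standard; see \cite{CCKR} for the method behind (ii).

\begin{lemma}[Decoupling and concentration]\label{lm:mix}
Let $\nu=\mu_\Lambda^{\xi,h}$.
\begin{enumerate}[(i)]
\item If $U,U'\subseteq\Lambda$ are at distance $m>r$, then $\big|\log\frac{\nu(\eta_U,\eta_{U'})}{\nu(\eta_U)\nu(\eta_{U'})}\big|\le C|U||U'|e^{-cm}$.
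\item For every function $g$, we have $\log\nu(e^{g-\nu(g)})\le C\sum_x{\rm osc}_x(g)^2$.
\end{enumerate}
\end{lemma}
\begin{proof}
Flipping $z\in U'$ multiplies $\nu(\eta_U|\eta_{U'})$ by $\nu(u\,|\,\eta_U,\eta_{U'})/\nu(u\,|\,\eta_{U'})$, where $u\in[c,C]$ depends only on the sites within distance $r$ of $z$. By Assumption \ref{as:ssm}, the numerator varies by at most $C|U|e^{-cm}$ as $\eta_U$ varies. This gives (i).

For (ii), fix a site $z$ and let $g_j$ be $g$ evaluated after emptying the sites at distance less than $j$ from $z$. Then $g_j-g_{j+1}$ depends only on sites at distance at least $j$ from $z$, and is bounded by $\sum_{|x-z|=j}{\rm osc}_x(g)$. Hence, when the sites are revealed one at a time, revealing $z$ changes the conditional mean of $g$ by at most $C\sum_xe^{-c|x-z|}{\rm osc}_x(g)$. The Azuma-Hoeffding and Young inequalities conclude the proof.
\end{proof}

Both bounds pass to infinite volume, including after conditioning on finitely many sites. By (ii), a centered function $g$ has $L^2$ and $L^4$ norms at most $C(\sum_x{\rm osc}_x(g)^2)^{1/2}$. By the entropy inequality, if $\mu(g)=0$ then every law $\nu$ satisfies
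\begin{equation}\label{eq:entineq}
\nu(g^2)\le C\big(H(\nu\,|\,\mu)+1\big)\sum_x{\rm osc}_x(g)^2.
\end{equation}

\begin{lemma}[Number of particles]\label{lm:number}
Let $\nu=\mu_\Lambda^{\xi,h}$ and $\bar n:=\nu(\cN_\Lambda)$. Suppose that $\max h-\min h$ is bounded, that $\bar n\ge1$, and that $\bar n/|\Lambda|$ is bounded away from $1$. Then, for all integers $j$ with $|j-\bar n|\le c\bar n$,
\[
\nu(\cN_\Lambda=j)\ge\frac c{|\Lambda|}\exp\Big(-C\frac{(j-\bar n)^2}{\bar n}\Big).
\]
If $h$ itself is bounded, this holds for all $0\le j\le|\Lambda|$. In particular, $\mu(\cX_N)\ge cN^{-d}$.
\end{lemma}
\begin{proof}
For any field, Assumption \ref{as:ssm} gives $|\Cov_\nu(\eta_x,\eta_z)|\le C\nu(\eta_x)e^{-c|x-z|}$, so
\begin{equation}\label{eq:varN}
\Var_\nu(\cN_\Lambda)\le C\nu(\cN_\Lambda).
\end{equation}
Under our hypotheses, all one-site conditional occupation probabilities are comparable to $\bar n/|\Lambda|$ and bounded away from $1$. If $\bar n$ is bounded then so is $j$, and each configuration with $j$ particles has probability at least $c|\Lambda|^{-j}$, which suffices.

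Suppose now that $\bar n$ is large. Call a set \emph{sparse} if its sites are at mutual distances greater than $r$, and choose a sparse $\Lambda'\subseteq\Lambda$ with $|\Lambda'|\ge c|\Lambda|$. Given the configuration off $\Lambda'$, the variable $\cN_\Lambda$ is a constant plus a sum of independent Bernoulli variables, whose parameters $p_x$ satisfy $\sum p_x\ge c\bar n$. By (\ref{eq:varN}), with probability at least $1/2$ its conditional mean is $j-u$ with $|u|\le|j-\bar n|+C\sqrt{\bar n}$. Multiplying each $p_x$ by $1+u/\sum p_x$ moves the mean to $j$, at an entropy cost at most $Cu^2/\bar n$. By the entropy inequality, the conditional expectation of $e^{\theta(\cN_\Lambda-j)}$ is thus at least $e^{-Cu^2/\bar n}$ for every $\theta\in\dR$.

The conditional law of $\cN_\Lambda$ is log-concave, so we may choose $\theta$ such that $j$ is a mode of the tilted law. This mode has mass at least $1/(|\Lambda|+1)$, and the bound follows. Finally, if $h$ is bounded, every configuration has probability at least $e^{-C|\Lambda|}$, which covers the remaining $j$.
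\end{proof}

Let $\cG_m$ be the $\sigma$-field generated by $\cN_{\Lambda_m}$ and the configuration outside $\Lambda_m$. Note that $\cG_{m+1}\subseteq\cG_m$. For $m\ge1$, define
\[
\zeta_i^m:=\langle\eta_{e_i}-\eta_0\,|\,\cG_m\rangle.
\]
This function depends only on the sites of $\Lambda_{m+r}$, and it is the same for every constant field. It vanishes when there is no interaction. In general it is very small.

\begin{lemma}[Canonical measures are flat]\label{lm:flat}
We have $\|\zeta_i^m\|_\infty\le Ce^{-cm}$.
\end{lemma}
\begin{proof}
Fix a boundary condition for $\Lambda=\Lambda_m$, with $m$ large, and a number of particles $j$. The cases $j\in\{0,|\Lambda|\}$ are trivial. Exchanging particles and holes preserves our hypotheses, so we may assume $1\le j\le|\Lambda|/2$. Choose the constant field for which the Gibbs measure $\nu$ in $\Lambda$ has $\nu(\cN_\Lambda)=j$, and consider the entire function
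\[
\Psi(z):=\nu\big((\eta_{e_i}-\eta_0)e^{z(\cN_\Lambda-j)}\big).
\]
Since (\ref{eq:varN}) holds for every field, Gr\"onwall's lemma gives $\nu(e^{x(\cN_\Lambda-j)})\le e^{Cjx^2}$ for real $|x|\le2\pi$. Thus $|\Psi(z)|\le e^{Cj|z|^2}$ for $|z|\le2\pi$. For real $z$ we gain a factor $Ce^{-cm}$, because the tilted measure is that close, on $\{0,e_i\}$, to a translation-invariant Gibbs measure.

Let $0<|t|\le\pi$. Applying the two-constants theorem in a half-disc of radius $2|t|$ centered at $0$, we get
\[
|\Psi({\rm i}t)|\le Ce^{-cm}e^{Cjt^2}.
\]
On the other hand, conditioning off a sparse set of size $c|\Lambda|$ that avoids $\{0,e_i\}$ gives $|\Psi({\rm i}t)|\le e^{-cjt^2}$. A weighted geometric mean of these two bounds yields $|\Psi({\rm i}t)|\le Ce^{-cm}$. By Fourier inversion, $|\nu((\eta_{e_i}-\eta_0){\bf 1}_{\cN_\Lambda=j})|\le Ce^{-cm}$. We conclude by dividing by $\nu(\cN_\Lambda=j)\ge c/|\Lambda|$.
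\end{proof}

\subsection{The slow modes control the entropy}

For a function $\varphi$ on the unit torus and a finite symmetric set $K\subset\dZ^d$, define
\[
Y(\varphi):=N^{-d/2}\sum_{x\in\dT_N}\varphi\Big(\frac xN\Big)\Big(\eta_x-\frac n{N^d}\Big),\qquad Y_k:=Y\big(u\mapsto e^{2\pi{\rm i}k\cdot u}\big),\qquad Q_K:=\sum_{k\in K}|Y_k|^2.
\]
Observe that $\cX_N=\{Y_0=0\}$. Also, $\sqrt{Q_K}$ is the supremum of $Y(\varphi)$ over real trigonometric polynomials with frequencies in $K$ and unit $L^2$ norm. Applying Lemma \ref{lm:mix} (ii) to a $\frac12$-net of this sphere gives
\begin{equation}\label{eq:Qtail}
\mu(Q_K\ge u)\le C_Ke^{-cu},
\end{equation}
where $c$ does not depend on $K$. In the next result, it is equally important that $C_0$ does not depend on $M$.

\begin{proposition}\label{pr:lsi}
There is a constant $C_0$ with the following property. For each integer $M\ge1$, there is a finite symmetric set $K(M)$, with $K(1)=\{0\}$, such that whenever $\mu(f^2)=1$,
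\[
\Ent_\mu(f^2)\le\frac{C_0N^2}{M^2}\,\cE(f)+C_0\,\mu\big(Q_{K(M)}f^2\big)+C_M\log N.
\]
\end{proposition}

To prove this, we cut the torus into independent cubes. Let $\ell:=\lfloor N/M\rfloor-r$. Let $I\subset\dZ/N\dZ$ be the complement of the $M$ intervals of length $\ell$ that start at $j\lfloor N/M\rfloor$, $0\le j<M$. A \emph{grid} is a set of the form
\[
W=\{x\in\dT_N\colon x_i\in I+a_i\text{ for some }i\},\qquad0\le a_1,\ldots,a_d\le N^{2/3}.
\]
Its complement consists of $M^d$ cubes of side $\ell$, which are independent under $\mu$ given $\eta_W$. We denote marginals on $W$ by a subscript.

\begin{lemma}[Some grid carries little entropy]\label{lm:grid}
For every law $\nu$, there is a grid $W$ such that
\[
H(\nu_W\,|\,\mu_W)\le2dN^{-1/2}\big(H(\nu\,|\,\mu)+1\big).
\]
\end{lemma}
\begin{proof}
We choose $a_1,\ldots,a_d$ in turn. Let $W'$ be the union of the slabs already chosen in the directions $1,\ldots,i-1$. With $m:=\lceil\log^2N\rceil$, consider
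\[
U_j:=\{x\colon x_i\in I+jm\}\setminus W',\qquad1\le j\le\sqrt N.
\]
These sets are at mutual distances at least $m/2$. By Lemma \ref{lm:mix} (i), their joint law under $\mu(\cdot\,|\,\eta_{W'})$ is within a factor $e$ of the product of its marginals. Relative entropy with respect to a product measure is super-additive, so
\[
\sum_j\Big(H(\nu_{W'\cup U_j}\,|\,\mu_{W'\cup U_j})-H(\nu_{W'}\,|\,\mu_{W'})\Big)\le H(\nu\,|\,\mu)+1.
\]
Take $a_i=jm$, where $j$ is the index of the smallest term.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:lsi}]
Let $\nu:=f^2\mu$ and $H:=H(\nu\,|\,\mu)$, and take $W$ from Lemma \ref{lm:grid}. We apply the chain rule, revealing first $\eta_W$, then the numbers $\cN_B$ of particles in the cubes $B$, and then the rest.

The first contribution is $o(1)(H+1)$. By (\ref{eq:yau}) and tensorization, the third is at most $C\ell^2\cE(f)$. The second is at most the $\nu$-expectation of minus the logarithm of the $\mu(\cdot\,|\,\eta_W)$-probability of the observed numbers. By Lemma \ref{lm:number}, it is bounded by
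\[
C\sum_B\nu(Z_B^2)+C_M\log N,\qquad\text{where}\qquad Z_B:=\ell^{-d/2}\big(\cN_B-\mu(\cN_B\,|\,\eta_W)\big).
\]

After rescaling by $N$, each $B$ converges to a cube of side $1/M$. Let $\varphi_B$ be the indicator of this limiting cube, multiplied by $M^{d/2}$, and let $\varphi_B^K$ be its projection onto the frequencies in $K$. The $\varphi_B$ are orthonormal, so Bessel's inequality gives $\sum_BY(\varphi_B^K)^2\le Q_K$.

The function $g_B:=Z_B-Y(\varphi_B^K)$ is centered under $\mu$. By Assumption \ref{as:ssm}, each of the $O(N^{d-1})$ sites of $W$ affects $\mu(\cN_B\,|\,\eta_W)$ by at most $C$. Hence
\[
\sum_x{\rm osc}_x(g_B)^2\le2\|\varphi_B-\varphi_B^K\|_2^2+o(1).
\]
By (\ref{eq:entineq}), we can choose $K=K(M)$ so that the terms $\nu(g_B^2)$ contribute at most $(H+1)/4$ in total. When $M=1$ we have $\varphi_B=1$, so $K=\{0\}$ works. Altogether,
\[
H\le C\ell^2\cE(f)+C\nu(Q_K)+C_M\log N+\tfrac12(H+1),
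\]
which is the claim.
\end{proof}

We use the proposition through Gross's argument \cite{Gross}, applied to a killed process.

\begin{lemma}[Regularization]\label{lm:gross}
Let $a,q\ge0$. Start from a sub-probability measure $\nu\le e^a\mu$, and kill the process as soon as $Q_{K(M)}>q$. The density $f_t$ of the surviving mass with respect to $\mu$ satisfies
\[
\log\|f_t\|_2\le C_0q+C_M\log N+a\exp\Big(-\frac{4M^2t}{C_0N^2}\Big).
\]
\end{lemma}
\begin{proof}
Put $\alpha:=C_0N^2/M^2$ and $p(u):=1+e^{-4(t-u)/\alpha}$. The function $f_u$ vanishes off $\{Q_{K(M)}\le q\}$, and solves $\partial_uf_u=Lf_u$ on this set. We have $-\mu(f^{p-1}Lf)\ge\frac{4(p-1)}{p^2}\cE(f^{p/2})$ for $f\ge0$. Therefore, by Proposition \ref{pr:lsi},
\[
\frac{\rm d}{{\rm d}u}\log\|f_u\|_{p(u)}\le\frac{p'}{p^2}\cdot\frac{\Ent_\mu(f_u^p)-\alpha\,\cE(f_u^{p/2})}{\mu(f_u^p)}\le\frac{p'}{p^2}\,(C_0q+C_M\log N).
\]
Integrate over $[0,t]$, and use $p(t)=2$ and $\log\|f_0\|_{p(0)}\le a(p(0)-1)$.
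\end{proof}

\subsection{Decomposition of the current}\label{sec:current}

In this subsection we work on $\dZ^d$, and $\|\cdot\|$ is the $L^2$ norm under $\langle\cdot\rangle$. The adjoint of $\nabla_b$ is
\[
\nabla_b^*g(\eta)=e^{-\nabla_b\cH(\eta)}g(\eta^b)-g(\eta).
\]
A \emph{flow} is a family $J=(J_b)$ of local functions, only finitely many of which are non-zero. Its divergence is $\dv J:=\sum_b\nabla_b^*J_b$. A \emph{form} is an element $\omega=(\omega_1,\ldots,\omega_d)$ of $(L^2)^d$, which we extend to all bonds by $\omega_{x+b_i}:=\tau_x\omega_i$. Each flow defines a form $\bar J$ by
\[
\bar J_i:=\sum_x\tau_{-x}J_{x+b_i},\qquad\text{so that}\qquad(\bar J,\omega)=\sum_b\langle J_b\,\omega_b\rangle.
\]
Let $w_i:=\rate_{b_i}(\eta_0-\eta_{e_i})$ be the particle current through $b_i$. Our goal is the following microscopic version of Fick's law.

\begin{proposition}\label{pr:fick}
The matrix $D$ is positive definite. For each $i$, each $\delta>0$ and all large enough $m$, there are a local function $F_i$ and a flow $J^i$ with $\|\bar J^i\|\le\delta$ such that
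\[
w_i+LF_i+\sum_jD_{ij}(\eta_{e_j}-\eta_0)=\dv J^i+\sum_jD_{ij}\zeta_j^m.
\]
\end{proposition}

Define forms $\theta^i$ and $\cD F$, for local $F$, by
\[
\theta^i_j:={\bf 1}_{i=j}(\eta_0-\eta_{e_i}),\qquad(\cD F)_j:=\nabla_{b_j}\sum_x\tau_xF.
\]
Let $\cZ$ be the closure of $\{\bar J\colon\dv J=0\}$. The next lemma is the characterization of closed forms due to Varadhan and Yau \cite{Var,VY}.

\begin{lemma}[Closed forms]\label{lm:closed}
Every $\omega\in\cZ^\perp$ lies in the closed span of the forms $\theta^i$ and $\cD F$.
\end{lemma}
\begin{proof}
Fix a finite sequence of bonds $\beta_1,\ldots,\beta_l$, and let $T_j$ be the composition of the first $j$ exchanges. Let $g$ be local and supported on $\{T_l\eta=\eta\}$. A change of variables gives a flow $J$ such that $\sum_j\langle g\cdot u_{\beta_j}\circ T_{j-1}\rangle=\sum_b\langle J_bu_b\rangle$ for all families $(u_b)$. Taking $u_b=\nabla_bf$ shows that $\dv J=0$. Taking $u_b=\omega_b$ then shows that $\omega$ sums to zero along every loop, almost surely.

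We may therefore define $\omega(\eta,\eta')$ as the sum of $\omega$ along any finite sequence of exchanges from $\eta$ to $\eta'$. Below, $\eta+{\bf 1}_x$ is $\eta$ with a particle added at the empty site $x$.

\emph{Step 1: removing the slope.} Let $z(x)$ be the empty site closest to $x$, with ties broken in a translation-invariant way. Set
\[
\alpha(x,x'):=\omega\big(\eta+{\bf 1}_{z(x)},\eta+{\bf 1}_{z(x')}\big).
\]
This quantity is translation covariant, and $\alpha(x,x'')=\alpha(x,x')+\alpha(x',x'')$.

We check that $\alpha(0,e_i)$ is integrable. To transfer the extra particle along a shortest lattice path, move the last particle on the path to the target, then move the previous one to the site just vacated, and so on. Every intermediate configuration differs from $\eta$ in at most five sites. On the event that the larger of $|z(0)|$ and $|z(e_i)|$ equals $j$, finite energy thus bounds $|\alpha(0,e_i)|$ by a function whose $L^2$ norm is polynomial in $j$. This event has probability at most $Ce^{-cj}$, so integrability follows from Cauchy-Schwarz.

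Let $p_i:=\langle\alpha(0,e_i)\rangle$. The ergodic theorem in each coordinate direction shows that $\alpha(x,x')-p\cdot(x'-x)$ is $o(|x'-x|)$ in $L^1$. After subtracting $\sum_ip_i\theta^i$ from $\omega$, we may assume that
\begin{equation}\label{eq:sublinear}
\max_{x,z\in\Lambda_{3\ell}}\big\langle(1-\eta_x)(1-\eta_z)\,|\omega(\eta+{\bf 1}_x,\eta+{\bf 1}_z)|\big\rangle=o(\ell)\qquad(\ell\to\infty).
\end{equation}

\emph{Step 2: a potential.} Integrating $\omega$ inside $\Lambda_{3\ell}$ gives a function $v$ such that $\nabla_bv=\omega_b$ for all $b\subset\Lambda_{3\ell}$. We first normalize it by $\langle v\,|\,\cG_{3\ell}\rangle=0$, so that (\ref{eq:yau}) yields
\begin{equation}\label{eq:vnorm}
\|v\|=O(\ell^{1+d/2}).
\end{equation}
Let $A_xf:=(1-\eta_x)(f(\eta+{\bf 1}_x)-f(\eta))$. By Lemma \ref{lm:mix}, we have $\|\sum_{x\in\Lambda_\ell}A_x^*1\|=O(\ell^{d/2})$, so the average of $\langle A_xv\rangle$ over $x\in\Lambda_\ell$ is $O(\ell)$. We add to $v$ a multiple of $\cN_{\Lambda_{3\ell}}-\rho|\Lambda_{3\ell}|$ to make this average zero. This preserves (\ref{eq:vnorm}) and the identities $\nabla_bv=\omega_b$.

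We now prove the following claim. If $(\gamma_x)_{x\in\Lambda_{2\ell+1}}$ are centered continuous functions with ${\rm osc}_z(\gamma_x)=O(e^{-c|x-z|})$ uniformly, then
\begin{equation}\label{eq:weak}
\Big\langle v\sum_x\gamma_x\Big\rangle=o(\ell^{d+1}).
\end{equation}

Fix a large $j$. Let $\gamma_x'$ be obtained from $\gamma_x$ by first freezing the sites outside $x+\Lambda_j$, and then subtracting the conditional mean given the sites outside $x+\Lambda_{2j}$. By Assumption \ref{as:ssm}, ${\rm osc}_z(\gamma_x-\gamma_x')=O(e^{-c\max(j,|x-z|)})$. By Lemma \ref{lm:mix} and (\ref{eq:vnorm}), replacing $\gamma$ with $\gamma'$ changes the left-hand side of (\ref{eq:weak}) by $O(e^{-cj}\ell^{d+1})$. It thus suffices to treat $\gamma'$ for fixed $j$.

In a finite box with a given boundary condition, only constants are annihilated by all the $A_z$. Hence every function with zero conditional mean is a sum of terms $A_z^*g$. We can therefore write $\sum_x\gamma_x'=\sum_{z\in\Lambda_{3\ell}}A_z^*g_z$, where the $g_z$ are uniformly bounded, vanish when $\eta_z=1$, and depend only on sites at bounded distance from $z$. Now,
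\[
(1-\eta_x)A_zv-(1-\eta_z)A_xv=(1-\eta_x)(1-\eta_z)\,\omega(\eta+{\bf 1}_x,\eta+{\bf 1}_z).
\]
Multiply by $g_z$, sum over $z$, and average over $x\in\Lambda_\ell$. With $u:=1-\cN_{\Lambda_\ell}/|\Lambda_\ell|$ and $u':=|\Lambda_\ell|^{-1}\sum_zg_z$, the estimate (\ref{eq:sublinear}) gives
\[
\sum_z\langle u\,g_zA_zv\rangle=\sum_{x\in\Lambda_\ell}\langle u'A_xv\rangle+o(\ell^{d+1}).
\]
Each site affects $u$ by $O(\ell^{-d})$, so
\[
\sum_zA_z^*\big((u-\langle u\rangle)g_z\big)=(u-\langle u\rangle)\sum_zA_z^*g_z+O(1).
\]
The two factors on the right have $L^4$ norms $O(\ell^{-d/2})$ and $O(\ell^{d/2})$. Replacing $u$ with $\langle u\rangle=1-\rho$ therefore costs $O(\|v\|)=o(\ell^{d+1})$. The same argument lets us replace $u'$ with $\langle u'\rangle$. Since $\sum_{x\in\Lambda_\ell}\langle A_xv\rangle=0$, we obtain $\sum_z\langle g_zA_zv\rangle=o(\ell^{d+1})$, which proves (\ref{eq:weak}).

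\emph{Step 3: localization.} Let $\cF_j:=\sigma(\eta_{\Lambda_j})$ and $v_j:=\langle v\,|\,\cF_j\rangle$. Consider the local function
\[
F:=\frac1\ell\sum_{\ell<j\le2\ell}\frac{v_j}{|\Lambda_j|},\qquad\text{for which}\qquad(\cD F)_i=\frac1\ell\sum_{\ell<j\le2\ell}\frac1{|\Lambda_j|}\sum_x\tau_{-x}\nabla_{x+b_i}v_j.
\]
For $b\subset\Lambda_{j-r}$, we have $\nabla_bv_j=\langle\omega_b\,|\,\cF_j\rangle$. By martingale convergence, the contribution of these bonds to $\cD F$ tends to $\omega$ in $L^2$. Let $\partial_j$ be the set of the other bonds that meet $\Lambda_j$, and let $\sigma^\ell$ be their contribution. Closed subspaces are weakly closed, so it remains to prove that $\sigma^\ell\to0$ weakly.

We first show that $\sigma^\ell$ is bounded. Fix $j$, and put $g_b:=\nabla_bv_j$ and $\Delta_j:=v_{j+r+1}-v_j$. Then
\[
\sum_{b\in\partial_j}\|g_b\|^2=\sum_{b\in\partial_j}\big\langle g_b\,\langle\omega_b\,|\,\cF_{j+r+1}\rangle\big\rangle-\Big\langle\Delta_j\sum_{b\in\partial_j}\nabla_b^*g_b\Big\rangle.
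\]
Given $\cF_j$, the variable $\Delta_j$ is centered, and $\nabla_b^*g_b$ depends only on sites within distance $r$ of $b$. By Lemma \ref{lm:mix} and finite energy, the mean conditional variance of $\sum_b\nabla_b^*g_b$ is at most $C\sum_b\|g_b\|^2$. Cauchy-Schwarz now gives
\[
\sum_{b\in\partial_j}\|\nabla_bv_j\|^2\le C\ell^{d-1}\|\omega\|^2+C\|\Delta_j\|^2.
\]
By orthogonality of martingale increments and (\ref{eq:vnorm}), the sum over $j$ is $O(\ell^{d+2})$. There are $O(\ell^d)$ pairs $(j,b)$, each with weight $O(\ell^{-d-1})$. Hence $\|\sigma^\ell\|=O(1)$.

Finally, for a fixed local function $g$, we have $\langle g\,\sigma_i^\ell\rangle=\ell^{-d-1}\langle v\sum_x\gamma_x\rangle$, where
\[
\gamma_x:=\sum_{j\colon x+b_i\in\partial_j}\frac{\ell^d}{|\Lambda_j|}\big\langle\tau_x\nabla_{b_i}^*g\,\big|\,\cF_j\big\rangle.
\]
This sum has a bounded number of terms, and Assumption \ref{as:ssm} shows that the $\gamma_x$ satisfy the hypotheses of (\ref{eq:weak}). Thus $\langle g\,\sigma_i^\ell\rangle\to0$. Local functions are dense, so the proof is complete.
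\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:fick}]
Let $g$ be local with $\langle g\,|\,\cG_m\rangle=0$. Solve $\sum_{b\subset\Lambda_m}\nabla_b^*\nabla_bu=g$, and set $J_b:=\nabla_bu$ for $b\subset\Lambda_m$. This flow has divergence $g$, and (\ref{eq:yau}) gives $\|\bar J\|\le Cm^{1+d/2}\|g\|$. Apply this to $\eta_{e_j}-\eta_0-\zeta_j^1$ and to the differences $\zeta_j^m-\zeta_j^{m+1}$. By Lemma \ref{lm:flat}, we obtain flows $J^{j,m}$ and a form $\vartheta^j$ such that
\[
\dv J^{j,m}=\eta_{e_j}-\eta_0-\zeta_j^m,\qquad\bar J^{j,m}\xrightarrow[m\to\infty]{}\vartheta^j.
\]

Every flow satisfies
\[
(\bar J,\theta^i)=\sum_xx_i\Cov(\dv J,\eta_x),\qquad(\bar J,\cD F)=\sum_x\Cov(\dv J,\tau_xF).
\]
By Lemmas \ref{lm:mix} and \ref{lm:flat}, the contribution of $\zeta_j^m$ to these sums vanishes as $m\to\infty$. Translation invariance then gives
\[
(\vartheta^j,\theta^i)=\chi{\bf 1}_{i=j},\qquad(\vartheta^j,\cD F)=0.
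\]
In particular, $\chi|p|^2\le C|p|\,\|\sum_ip_i\theta^i+\cD F\|$ for all $p$ and $F$, so $D$ is positive definite.

Write $\rate\omega:=(\rate_{b_i}\omega_i)_i$. Let $\omega^i$ be $\theta^i$ minus its projection onto the closure of $\{\cD F\}$, for the scalar product $(\rate\,\cdot,\cdot)$. By (\ref{eq:GK}), we have $(\rate\omega^i,\cD F)=0$ and $(\rate\omega^i,\theta^j)=2\chi D_{ij}$. Consequently,
\[
\sum_jD_{ij}\vartheta^j-\tfrac12\rate\omega^i
\]
is orthogonal to every $\theta^j$ and every $\cD F$. By Lemma \ref{lm:closed}, it belongs to $\cZ$. Approximate it by $\bar J'$ with $\dv J'=0$, and approximate $\omega^i$ by $\theta^i+\cD F_i$. For large $m$, the flow
\[
J_b^i:=\sum_jD_{ij}J_b^{j,m}-\tfrac12\big({\bf 1}_{b=b_i}w_i+\rate_b\nabla_bF_i\big)-J'_b
\]
then satisfies $\|\bar J^i\|\le\delta$. By detailed balance, $\nabla_b^*(\rate_bg)=-2\rate_bg$ whenever $g(\eta^b)=-g(\eta)$. The middle term therefore has divergence $w_i+LF_i$, as required.
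\end{proof}

\subsection{The slow modes relax linearly}

We return to the torus. Call $y$ \emph{admissible} if $\log^2N\le y\le N^{d/2}/\log N$.

\begin{proposition}\label{pr:linear}
Fix $k\ne0$ and $A,T,\varepsilon>0$. If $y$ is admissible and $\nu\le e^{Ay^2}\mu$ is a sub-probability measure, then
\[
\PP_\nu\Big(\sup_{t\le T}\big|Y_k(X_{tN^2})-e^{-\lambda_kt}\,Y_k(X_0)\big|>\varepsilon y\Big)\quad\text{is negligible.}
\]
\end{proposition}
\begin{proof}
It suffices to treat $Y=Y(\varphi)$, where $\varphi(u)$ is $\cos(2\pi k\cdot u)$ or $\sin(2\pi k\cdot u)$. Fix a small $\delta>0$ and a large $m$, and take $F_i$ and $J^i$ from Proposition \ref{pr:fick}. With $\psi_i(x):=N\big(\varphi(\frac{x+e_i}N)-\varphi(\frac xN)\big)$, define
\[
U:=N^{-1-d/2}\sum_{i,x}\psi_i(x)\,\tau_xF_i,\qquad R:=N^{-d/2}\sum_{i,x}\psi_i(x)\,\tau_x\Big(\dv J^i+\sum_jD_{ij}\zeta_j^m\Big).
\]
We have $LY=N^{-1-d/2}\sum_{i,x}\psi_i(x)\tau_xw_i$. Proposition \ref{pr:fick} and a summation by parts yield
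\begin{equation}\label{eq:drift}
L(Y+U)=-\lambda_{k,N}Y+N^{-1}R,
\end{equation}
where $\lambda_{k,N}:=\sum_{i,j}D_{ij}(e^{2\pi{\rm i}k_i/N}-1)(e^{-2\pi{\rm i}k_j/N}-1)$ is positive and $N^2\lambda_{k,N}\to\lambda_k$.

\emph{Step 1: a quadratic-form bound on $R$.} We claim that, whenever $\mu(f^2)=1$,
\begin{equation}\label{eq:form}
|\mu(Rf^2)|\le\sqrt{\cE(f)\,\mu(Gf^2)}+e^{-cN},
\end{equation}
for a function $G\ge0$ such that $\mu(G>C_k\delta^2)\le e^{-c_{k,\delta}N^d}$.

The part of $R$ involving $\dv J^i$ contributes $N^{-d/2}\sum_b\mu(V_b\nabla_b(f^2))$, where
\[
V_{x+b_j}=\sum_i\psi_i(x)\,\tau_x\bar J^i_j+O(1/N).
\]
Write $\nabla_b(f^2)=(f(\eta^b)+f(\eta))\nabla_bf$. By Cauchy-Schwarz and finite energy, this contribution is at most $C\sqrt{\cE(f)\mu(G'f^2)}$, where
\[
G'(\eta):=N^{-d}\sum_b\big(V_b(\eta)^2+V_b(\eta^b)^2\big).
\]
We have $\mu(G')\le C_k\delta^2+o(1)$, and each site affects $G'$ by $O(N^{-d})$. Lemma \ref{lm:mix} thus gives the required tail bound for $G'$.

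For the other part of $R$, write $\zeta_j^m=\sum_{m\le l<l_N}(\zeta_j^l-\zeta_j^{l+1})+\zeta_j^{l_N}$, with $l_N:=\lfloor N/4\rfloor$. By Lemma \ref{lm:flat}, the last term contributes at most $e^{-cN}$. The function $g:=\zeta_j^l-\zeta_j^{l+1}$ is centered given $\cG_{l+1}$. With $\bar f:=\mu(f\,|\,\cG_{l+1})$, the Poincar\'e inequality in (\ref{eq:yau}) gives
\[
|\mu(gf^2)|=\big|\mu\big(g(f-\bar f)(f+\bar f)\big)\big|\le Cl\,\|g\|_\infty\Big(\sum_{b\subset\Lambda_{l+1}}\mu\big((\nabla_bf)^2\big)\Big)^{1/2}.
\]
Summing over translations and over $l$, we get a contribution at most $C_k\sqrt{\cE(f)}\sum_{l\ge m}l^{1+d/2}e^{-cl}$. This is less than $\delta\sqrt{\cE(f)}$ if $m$ is large. Thus (\ref{eq:form}) holds with $G:=C(G'+\delta^2)$.

\emph{Step 2: the error terms.} By (\ref{eq:form}), for each $a\in\dR$, the largest eigenvalue of $L+aR-a^2G/4$ is at most $|a|e^{-cN}$. Apply the Feynman-Kac formula and Markov's inequality with $a=\pm2\varepsilon y/(C_k\delta^2TN)$. For each $t\le TN^2$, this gives
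\[
\PP_\mu\Big(\Big|\frac1N\int_0^tR(X_u)\dd u\Big|>\varepsilon y,\ \sup_{u\le t}G(X_u)\le C_k\delta^2\Big)\le4\exp\Big(-\frac{\varepsilon^2y^2}{C_k\delta^2T}\Big).
\]
We choose $\delta$ so that the right-hand side is at most $4e^{-3Ay^2}$. Since $\|R\|_\infty=O(N^{d/2})$, a union bound over the multiples of $N^{-d}$ handles all $t\le TN^2$ at once, with $2\varepsilon$ in place of $\varepsilon$.

Next, $U$ is centered because $\sum_x\psi_i(x)=0$, and $\sum_x{\rm osc}_x(U)^2=O(N^{-2})$. Hence $\mu(|U|>\varepsilon y)\le e^{-3Ay^2}$. As $y^2=o(N^d)$, we also have $\mu(G>C_k\delta^2)\le e^{-3Ay^2}$. The stationary process visits a set $E$ before time $t$ with probability at most $(1+CN^dt)\mu(E)$. Altogether, outside an event of $\PP_\mu$-probability at most $e^{-2Ay^2}$,
\[
\sup_{t\le TN^2}\Big|\frac1N\int_0^tR(X_u)\dd u\Big|\le2\varepsilon y,\qquad\sup_{t\le TN^2}|U(X_t)|\le\varepsilon y,\qquad|Y(X_0)|\le C\sqrt A\,y.
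\]
Since $\PP_\nu\le e^{Ay^2}\PP_\mu$, the exceptional event is negligible under $\PP_\nu$.

The Dynkin martingale of $Y+U$ is estimated directly, from any starting point. Its jumps are $O(N^{-1-d/2})$, and its predictable quadratic variation at time $TN^2$ is $O(1)$. By Freedman's inequality, it stays below $\varepsilon y$ in absolute value, except with negligible probability.

Integrating (\ref{eq:drift}), we conclude that outside a negligible event,
\[
\sup_{t\le TN^2}\Big|Y(X_t)-Y(X_0)+\lambda_{k,N}\int_0^tY(X_u)\dd u\Big|\le5\varepsilon y.
\]
Variation of constants gives $|Y(X_t)-e^{-\lambda_{k,N}t}Y(X_0)|\le10\varepsilon y$. Replacing $\lambda_{k,N}$ with $\lambda_k/N^2$ costs $o(y)$. As $\varepsilon$ is arbitrary, the result follows.
\end{proof}

\subsection{Iterating over scales}

Let $K_\star:=\{k\colon\lambda_k=\lambda\}$, and let $Z:=\sqrt{Q_{K_\star}}$ be the amplitude of the slowest modes. Let $\lambda'$ be the smallest value of $\lambda_k$ that exceeds $\lambda$.

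Given $A\ge1$, we denote by $\cW(y)$ the set of sub-probability measures $\nu\le e^{Ay^2}\mu$ carried by $\cX_N\cap\{Z\le y\}$. We denote by $\cW^\circ(y)$ the subset of those carried by $\{y/2\le Z\le y\}$.

\begin{proposition}[One round]\label{pr:round}
Fix $A$ large enough, and then $T$ large enough. Let $y$ be admissible, and set $z:=e^{-\lambda T}y$. After removing a negligible mass from $\nu P_{TN^2}$:
\begin{enumerate}[(i)]
\item if $\nu\in\cW(y)$, the remaining measure belongs to $\cW(2z)$;
\item if $\nu\in\cW^\circ(y)$, it is a sum of three measures, in $\cW^\circ(z/2)$, $\cW^\circ(z)$ and $\cW^\circ(2z)$.
\end{enumerate}
\end{proposition}
\begin{proof}
Choose $M$ such that $Ae^{-4M^2/C_0}\le\frac12e^{-2\lambda T}$, and let $K:=K(M)\cup K_\star$. By (\ref{eq:Qtail}), we have $Q_K(X_0)\le C_1Ay^2$ outside a negligible event, where $C_1$ does not depend on $K$. We require $T>1$ to be so large that
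\[
\sqrt{C_1A}\,e^{-(\lambda'-\lambda)(T-1)}\le1.
\]
Apply Proposition \ref{pr:linear} to each non-zero $k\in K$, with $\varepsilon:=e^{-\lambda T}/(4\sqrt{|K|})$, and recall that $Y_0=0$ on $\cX_N$. Outside a negligible event, we obtain
\begin{equation}\label{eq:Z}
\big|Z(X_{TN^2})-e^{-\lambda T}Z(X_0)\big|\le z/4,
\end{equation}
and, for all $t\in[T-1,T]$,
\[
\sqrt{Q_K(X_{tN^2})}\le e^{-\lambda t}y+e^{-\lambda't}\sqrt{C_1A}\,y+z/4\le3e^\lambda z.
\]

We therefore lose only a negligible mass by killing the process whenever $Q_{K(M)}>9e^{2\lambda}z^2$ during this last time interval. At its beginning, the law is still at most $e^{Ay^2}\mu$, because $\mu$ is invariant. By Lemma \ref{lm:gross}, the surviving density $f$ at time $TN^2$ satisfies
\[
\log\|f\|_2\le(9C_0e^{2\lambda}+1)z^2.
\]
If $A\ge4(18C_0e^{2\lambda}+3)$, the set $\{f>e^{Az^2/4}\}$ carries a mass at most $e^{-z^2}$, which is negligible. What remains is bounded by $e^{A(z/2)^2}\mu$. Both claims now follow from (\ref{eq:Z}), which gives $Z\le5z/4$, and also $Z\ge z/4$ in case (ii).
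\end{proof}

For the lower bound, we need a starting point.

\begin{lemma}\label{lm:start}
If $A$ is large enough, then $\cW^\circ(y)$ contains a probability measure for some admissible $y\ge N^{d/2}/\log^2N$.
\end{lemma}
\begin{proof}
Let $y_1:=N^{d/2}/\log^2N$ and $Y:=\sqrt2\,{\rm Re}\,Y_k$ for some $k\in K_\star$, so that $|Y|\le Z$. The function
\[
\Gamma(a,a'):=\log\mu\big(e^{aY+a'Y_0}\big)
\]
is non-negative and vanishes at the origin. For $|a|,|a'|\le N^{d/2}$, the tilted measure is a Gibbs measure with a bounded field. Under such a measure, the variance of $\sum_xu_x\eta_x$ is comparable to $\sum_xu_x^2$. Indeed, the upper bound follows from Lemma \ref{lm:mix}, and the lower bound from conditioning off a sparse set that carries a fixed fraction of $\sum_xu_x^2$.

The Hessian of $\Gamma$ thus lies between $c\,{\rm I}$ and $C\,{\rm I}$ on this square. Hence $\nabla\Gamma=(y_1,0)$ at some point of norm at most $Cy_1$. By Lemmas \ref{lm:mix} and \ref{lm:number}, the corresponding tilted measure gives mass at least $cN^{-d}$ to $\cX_N\cap\{|Y-y_1|\le y_1/2\}$. On this event, its density with respect to $\mu$ is at most $e^{Cy_1^2}$. Therefore
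\[
\mu\big(\cX_N\cap\{Z\ge y_1/2\}\big)\ge e^{-Cy_1^2}.
\]
By (\ref{eq:Qtail}), at least half of this mass lies in $\{Z\le C'y_1\}$ for a large constant $C'$. So, for one of boundedly many values $y=2^jy_1$, $j\ge0$, the event $\cX_N\cap\{y/2\le Z\le y\}$ has mass at least $e^{-Cy^2}$. Condition $\mu$ on it.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Fix $A$ as in Proposition \ref{pr:round} and Lemma \ref{lm:start}. Let $T$ be large, and put $\epsilon:=\frac{\log2}{\lambda T}$. Recall that $t=\frac s\lambda N^2\log N$, and that $H_N$ and $d_N$ are non-increasing.

\emph{Lower bounds.} Let $s<d/2$, and take $T$ so large that $s(1+\epsilon)<d/2$ and $\epsilon<1$. Start from the measure of Lemma \ref{lm:start}, and apply Proposition \ref{pr:round} (ii) to every piece, for $j:=\lceil t/(TN^2)\rceil$ rounds. All the scales encountered are admissible. The number of pieces is at most $3^j$, which is polynomial in $N$, so the total mass removed is negligible.

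At time $jTN^2\ge t$, we thus have $Z\ge y_*$ with probability $1-o(1)$, where $y_*=N^{d/2-s(1+\epsilon)-o(1)}$. In contrast, (\ref{eq:Qtail}) and Lemma \ref{lm:number} give $\pi_N(Z\ge y_*)\le CN^de^{-cy_*^2}$. By convexity in the initial law, $d_N(t)\to1$ and $H_N(t)\ge cy_*^2$. Since $T$ is arbitrary, $H_N(t)\ge N^{d-2s-o(1)}$.

\emph{Upper bound on the entropy.} Start from any $\eta\in\cX_N$, whose Dirac mass is at most $e^{CN^d}\mu$. Apply Lemma \ref{lm:gross} with $M=1$ and $q=0$. No killing occurs, because $K(1)=\{0\}$. At time $t_0:=C_0N^2\log\log N$, the density satisfies
\[
\log\|f_{t_0}\|_2\le CN^d/\log^4N.
\]
Let $y_0:=N^{d/2}/\log N$. By Markov's inequality, Cauchy-Schwarz and (\ref{eq:Qtail}), the sets $\{f_{t_0}>e^{y_0^2}\}$ and $\{Z>y_0\}$ carry a negligible mass. Once they are removed, the law belongs to $\cW(y_0)$.

Now iterate Proposition \ref{pr:round} (i). Up to a negligible mass, the law at time $t_0+jTN^2$ belongs to $\cW(y_j)$, where $y_j:=y_0e^{-(1-\epsilon)\lambda Tj}$. This holds up to and including the first index $j_*$ for which $y_{j_*}<\log^2N$. We have $\mu\le\pi_N$ on $\cX_N$, and every law on $\cX_N$ has relative entropy at most $CN^d$. By convexity,
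\[
H_N(t_0+jTN^2)\le Ay_j^2+o(1)\qquad(j\le j_*).
\]
For $s<d/2$, this gives $H_N(t)\le N^{d-2s(1-\epsilon)+o(1)}$. Letting $T\to\infty$ completes the proof of (i).

\emph{The last stage.} Let $s>d/2$, and take $T$ so large that $s(1-\epsilon)>d/2$. Then $t_1:=t_0+j_*TN^2$ satisfies $t-t_1\ge c_sN^2\log N$. After removing a negligible mass and normalizing, the law at time $t_1$ is a probability measure $\nu\le e^a\mu$ on $\cX_N$, with $a:=2A\log^4N$. It remains to show that $H(\nu P_{t-t_1}\,|\,\pi_N)\to0$, uniformly over such $\nu$.

Fix $u\ge0$ and let $\nu':=\nu P_u\le e^a\mu$. Lemma \ref{lm:grid} with $M=1$ provides a grid $W$ such that $H(\nu'_W\,|\,\mu_W)\le CaN^{-1/2}$. The same bound holds for $\pi_N$, because $H(\pi_N\,|\,\mu)\le C\log N$; by translation invariance, it holds for the same $W$. Pinsker's inequality then shows that the marginals of $\nu'$ and $\pi_N$ on $W$ are within total-variation distance $N^{-1/5}$.

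The ratio $g$ of these marginals is at most $e^a$, and $g\log g\le(1+a)(g-1)_+$ on $[0,e^a]$. Their relative entropy is therefore at most $N^{-1/6}$. Given $\eta_W$, the measure $\pi_N$ is a Gibbs measure in a single cube with a fixed number of particles. The chain rule and (\ref{eq:yau}) thus give
\[
H(\nu'\,|\,\pi_N)\le N^{-1/6}+CN^2\sum_b\pi_N\Big(\big(\nabla_b\sqrt{\nu'/\pi_N}\big)^2\Big)\le N^{-1/6}-CN^2\frac{\rm d}{{\rm d}u}H(\nu P_u\,|\,\pi_N).
\]
Consequently, $H(\nu P_u\,|\,\pi_N)\le N^{-1/6}+ae^{-cu/N^2}$. At $u=t-t_1$, this tends to zero. Hence $H_N(t)\to0$, and $d_N(t)\to0$ by Pinsker's inequality.
\end{proof}

\section{Applications}\label{sec:app}

To apply Theorem \ref{th:main}, only Assumption \ref{as:ssm} has to be checked.

\subsection{The Ising Model}

Let $\sigma_x:=2\eta_x-1$ and $\cH:=-\beta\sum_{\{x,z\}}\sigma_x\sigma_z$, where the sum runs over nearest-neighbor bonds. Let $\beta_c(d)$ be the critical inverse temperature, with $\beta_c(1)=\infty$. The usual rates are the Metropolis rates $\min(1,e^{-\nabla_b\cH})$ and the heat-bath rates $(1+e^{\nabla_b\cH})^{-1}$. For either choice, the lattice symmetries force (\ref{eq:GK}) to be a scalar matrix, whose value we denote by $D(\beta,\rho)$.

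\begin{corollary}
Let $d\ge1$, $0\le\beta<\beta_c(d)$ and $\rho\in(0,1)$. The Kawasaki dynamics of the Ising model on $\dT_N$ at density $\rho$ has a cutoff, in total variation and in relative entropy, at time
\[
\frac{d\,N^2\log N}{8\pi^2D(\beta,\rho)}.
\]
\end{corollary}
\begin{proof}
We use the inequality of Ding, Song and Sun \cite{DSS}: in a finite ferromagnetic Ising model, the change in the mean of $\sigma_x$ caused by switching a set of pinned spins from minus to plus is largest when the external field vanishes. Apply it to the single pinned site $z$, treating the other boundary spins as part of the field. By monotone coupling and Griffiths' inequality, the total-variation distance in Assumption \ref{as:ssm} is at most
\[
\sum_{x\in U}\langle\sigma_x\sigma_z\rangle_{\beta,0},
\]
where $\langle\cdot\rangle_{\beta,0}$ is the zero-field measure on $\dZ^d$ or on the torus. For $\beta<\beta_c$, this correlation decays exponentially on $\dZ^d$ \cite{ABF}. Iterating the Simon-Lieb inequality \cite{Lieb} over boxes of a large fixed size gives exponential decay on the torus too, uniformly in $N$. Thus Assumption \ref{as:ssm} holds, and Theorem \ref{th:main} applies with $\lambda=4\pi^2D(\beta,\rho)$.
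\end{proof}

\subsection{General Interactions}

No sign condition is needed at high temperature or in dimension one.

\begin{corollary}
The conclusions of Theorem \ref{th:main} hold if $d=1$, or if $\sum_{A\ni0,\,|A|\ge2}|\Phi_A|$ is below a positive threshold depending only on $d$ and $r$.
\end{corollary}
\begin{proof}
In the second case, any two one-site conditional laws at a given site are close in total variation, uniformly in the field. Assumption \ref{as:ssm} then follows from subcritical disagreement percolation \cite{BM}.

If $d=1$, any two conditional laws of a block of $r$ consecutive sites have a bounded ratio, uniformly in the field. They can therefore be coupled to agree with probability at least $c$. Couple the two Gibbs measures block by block to the right of $z$ until some block agrees, and then do the same to the left. By the Markov property, the remaining sites can be made to agree as well. The explored region has exponential tails, which gives Assumption \ref{as:ssm}.
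\end{proof}

\subsection{Exclusion Processes with Speed Change}

When $\Phi=0$, Assumption \ref{as:ssm} is trivial and $\pi_N$ is uniform. The rates may still depend on the neighboring particles, so the dynamics is in general neither attractive nor of gradient type.

\begin{corollary}
Every exclusion process with positive, local, translation-covariant rates satisfying $\rate_b(\eta)=\rate_b(\eta^b)$ has a cutoff at time $\frac d{2\lambda}N^2\log N$, at every density $\rho\in(0,1)$.
\end{corollary}

For $\rate_b=1$, the infimum in (\ref{eq:GK}) is attained at $F=0$ and $D$ is the identity. The cutoff time becomes $dN^2\log N/(8\pi^2)$, which agrees with Lacoin's value on the circle \cite{Lac2}.

\end{document}
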